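\documentclass[12pt]{amsart}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[a4paper,top=3.2cm,bottom=3.2cm,left=26mm,right=26mm]{geometry}
\usepackage{hyperref}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\V}{\mathbb{V}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\Vir}{\mathrm{Vir}}
\newcommand{\tVir}{\widetilde{\mathrm{Vir}}}
\newcommand{\WP}{\mathrm{WP}}
\newcommand{\PU}{\mathrm{PU}}
\newcommand{\id}{\mathrm{id}}
\newcommand{\ph}{\varphi}
\newcommand{\nv}[1]{\|#1\|_{\V}}
\newcommand{\ban}[1]{\langle #1\rangle}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\osc}{osc}
\DeclareMathOperator{\sgn}{sgn}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
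\newtheorem{remark}[theorem]{Remark}

\begin{document}

\title{The Weil--Petersson threshold in the Virasoro--Bott group}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We determine the pairs of points at zero geodesic distance in the Virasoro--Bott group, for the right invariant Sobolev metrics of every real order $s$. This answers a question of Bauer, Bruveris, Harms and Michor. The distance vanishes identically for $s\le 1/2$, it vanishes exactly along the center for $1/2<s<3/2$, and it separates points for $s\ge 3/2$. The collapse comes from a Hilbertian H-type group underlying the Bott cocycle, where an idea of Magnani and Tiberio applies. The same group yields the optimal regularity for positive energy representations of circle diffeomorphisms. For every nontrivial irreducible one, the closure of its image is the group of Weil--Petersson homeomorphisms. In particular, these representations extend to Sobolev diffeomorphisms of any order $s>3/2$, in place of the previous range $s>3$.
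\end{abstract}

\maketitle

\tableofcontents

\section{Introduction}

Infinite dimensional Lie groups link Riemannian Geometry with Hydrodynamics and with Representation Theory. A basic example is the {\em Virasoro--Bott group} $\Vir$, the one dimensional central extension of the group $G$ of smooth, orientation preserving diffeomorphisms of the circle, \cite{Bott}. The geodesics of its right invariant $L^2$ metric are described by the Korteweg--de Vries equation, \cite{OK}, and those of its $H^1$ metric by the dispersive Camassa--Holm equation, \cite{Mis}. Its unitary representations are the symmetries of chiral conformal field theories. General references are the monographs \cite{KW,Ner}.

These metrics are weak, so their geodesic distances may be {\em degenerate}, that is, they may vanish between distinct points. The phenomenon goes back to \cite{EP,MM}, and more recent accounts are in \cite{BHP,JM}. On $G$ the picture is complete: by a theorem of Bauer, Bruveris, Harms and Michor, \cite{BBHM13}, the $H^s$ distance vanishes identically for $s\le1/2$ and separates points for $s>1/2$.

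The same authors proved that the $L^2$ distance vanishes on $\Vir$, \cite{BBHM12}, and in \cite{BBHM13} they asked whether their results for fractional orders carry over to this group. The range $0<s<1$ is recorded as an open question in the survey \cite[Section~7.4]{BBM}. In the present paper we answer the question for all real orders. The vanishing result carries over, but the separation of points does not, and a second critical order appears. We write the points of $\Vir$ as pairs $(\ph,\alpha)\in G\times\R$.

\begin{theorem}\label{intro:Sobolev}
Let $d_s$ be the geodesic distance of the right invariant $H^s$ metric on $\Vir$.
\begin{enumerate}
\item If $s\le 1/2$, then $d_s$ vanishes identically.
\item If $1/2<s<3/2$, then $d_s((\ph,\alpha),(\psi,\gamma))=0$ if and only if $\ph=\psi$.
\item If $s\ge 3/2$, then $d_s$ separates points.
\end{enumerate}
\end{theorem}

The starting point is an idea of Magnani and Tiberio, \cite{MT}. In a Hilbertian H-type group, they take unit vectors $w$ that are small for the weak metric and they pair them with $Jw$, where $J$ is the operator of the H-type structure. Horizontal curves in the planes spanned by $w$ and $Jw$ reach a fixed central element with arbitrarily small length.

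Although $\Vir$ is not nilpotent, the map $\ph\mapsto\log\ph'$ sends its horizontal curves to those of an H-type group modeled on $H^{1/2}$, where $J$ is the Hilbert transform. The metric is not carried to an invariant one. We overcome this difficulty by moving inside three dimensional subgroups, where lengths can be computed exactly. The argument covers all {\em graded} metrics
\[
\|(u,a)\|_\lambda^2=\sum_{k\in\Z}\lambda_k|\hat u_k|^2+a^2,
\]
see Section~\ref{sect:metrics}. We denote by $d_\lambda$ and $d^G_\lambda$ the corresponding distances on $\Vir$ and on $G$. The next statement joins Theorem~\ref{thm:collapse} and Theorem~\ref{thm:separation}.

\begin{theorem}[Characterization of the collapse of the center]\label{intro:graded}
If $\liminf_{k\to\infty}\lambda_k/k^3=0$, then
\[
d_\lambda((\ph,\alpha),(\psi,\gamma))=d^G_\lambda(\ph,\psi)
\]
for all points of $\Vir$. Otherwise $d_\lambda$ separates points, and the distance from the unit element to $(\id,\alpha)$ equals $|\alpha|$ for small $|\alpha|$.
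\end{theorem}

As a consequence, for $s<3/2$ no geodesic with nonzero central velocity minimizes length, on any time interval, see Corollary~\ref{cor:minimizing}. This includes the dispersive Camassa--Holm equation. For $s=0$, a stronger failure of minimality is due to Bruveris, \cite{Bru}.

The order $3/2$ is that of the Weil--Petersson metric, and it also decides a problem in Representation Theory. The nontrivial irreducible projective representations of $G$ with positive energy are the lowest weight representations $\pi_{c,h}$ with $c>0$, \cite{GW,NS}. How far can they be extended to nonsmooth maps? Carpi, Del Vecchio, Iovieno and Tanimoto extended them to the groups $\mathcal D^s$ of $H^s$ diffeomorphisms with $s>3$, leaving the optimal regularity open, \cite{CDIT}. For vacuum representations with integer $c$, the range $s>2$ is obtained in \cite{DIT}. To our knowledge, \cite{CDIT} is the best previous result for general $c$ and $h$.

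Let $\WP$ be the group of {\em Weil--Petersson homeomorphisms}. By a theorem of Shen, \cite{Shen}, it consists of the absolutely continuous, orientation preserving homeomorphisms $\ph$ with $\log\ph'\in H^{1/2}$. We give the projective unitary group $\PU(\cH)$ the quotient of the strong topology.

\begin{theorem}[Closure of positive energy representations]\label{intro:closure}
Every representation $\pi_{c,h}:G\to\PU(\cH)$ with $c>0$ extends to an isomorphism of topological groups from $\WP$ onto the closure of $\pi_{c,h}(G)$.
\end{theorem}

Thus the extension to $\WP$ always exists, and nothing further can be reached by continuity. For the classical scales we obtain sharp ranges.

\begin{corollary}\label{intro:scales}
Every $\pi_{c,h}$ with $c>0$ extends continuously to $\mathcal D^s$ for $s>3/2$ and to the $C^{1,\mu}$ diffeomorphisms for $\mu>1/2$. It is not continuous for the topologies induced on $G$ by the $H^{3/2}$ norm or by the $C^{1,1/2}$ norm.
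\end{corollary}

Both results are proved in Section~\ref{sect:rep}. The extension follows from a Lipschitz estimate for the $H^{3/2}$ geodesic distance. The converse uses the Fock representation of the same H-type group, which detects the strong norm of $\log\ph'$.

Several ingredients are known. The relation of the Bott cocycle with the Heisenberg group and the twisted Fock representations are classical, \cite{Seg,KR,Ner}. The exponent $1/2$ for $\log\ph'$ appears in the work of Hurder--Katok and of Tsuboi on the Godbillon--Vey class, \cite{HK,Tsu}. The action of homeomorphisms on $H^{1/2}$ is studied in \cite{NagSul}. Takhtajan and Teo proved that $\WP$ is a topological group and characterized it by a Hilbert--Schmidt condition, \cite{TT}; through Shale's criterion, this already singles out $\WP$ for the Fock representation, where $c=1$. Proposition~\ref{prop:Cauchy} is essentially contained in \cite{TT,Shen,GBR}, and we include a direct proof. Finally, the $H^{3/2}$ condition for the stress tensor on finite energy vectors appears in \cite{CW}.

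\section{The Virasoro--Bott group and its H-type group}\label{sect:Htype}

We set $S^1=\R/2\pi\Z$ and we identify vector fields on $S^1$ with smooth real functions. Primes denote derivatives in $x\in S^1$, dots denote time derivatives, and $\hat f_k=\frac1{2\pi}\int_0^{2\pi}fe^{-ikx}dx$. Let $\V$ be the Hilbert space of real $H^{1/2}$ functions modulo constants, with the norm
\begin{equation}\label{eq:Douglas}
\nv{f}^2=\sum_{k\in\Z}|k|\,|\hat f_k|^2=\frac1{4\pi^2}\int_0^{2\pi}\!\!\int_0^{2\pi}\frac{(f(x)-f(y))^2}{|e^{ix}-e^{iy}|^2}\,dx\,dy.
\end{equation}
We consider the skew-symmetric form and the Hilbert transform
\[
\beta(f,g)=\frac1{2\pi}\int_0^{2\pi}fg'\,dx,\qquad (\widehat{Jf})_k=-i\sgn(k)\hat f_k.
\]
Parseval's identity gives $\beta(f,g)=\ban{Jf,g}_\V$, and $J$ is an isometry with $J^2=-\mathrm{Id}$. In particular,
\begin{equation}\label{eq:Htype}
|\beta(f,g)|\le\nv f\nv g\qquad\text{and}\qquad\beta(f,Jf)=\nv f^2.
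\end{equation}
Therefore $\V\oplus\R$, with the bracket $\beta$, is a Hilbertian H-type group in the sense of \cite{MT}. A change of variables shows that
\begin{equation}\label{eq:invariance}
\beta(f\circ\ph,g\circ\ph)=\beta(f,g)\qquad\text{for all }\ph\in G.
\end{equation}

The Virasoro--Bott group is $\Vir=G\times\R$ with the product
\begin{equation}\label{eq:product}
(\ph,\alpha)(\psi,\gamma)=\Big(\ph\circ\psi,\ \alpha+\gamma+\frac12\beta\big((\log\ph')\circ\psi,\log\psi'\big)\Big).
\end{equation}
Its unit element is $e=(\id,0)$, and the elements $(\id,\alpha)$ are central. Other normalizations of the cocycle only rescale the coordinate $\alpha$.

All curves will be continuous and piecewise smooth. The {\em velocity} of a curve $g_t$ is its right logarithmic derivative $\dot g_tg_t^{-1}$. For a curve $\ph_t$ in $G$, it is the vector field $u_t=\dot\ph_t\circ\ph_t^{-1}$.

\begin{lemma}\label{lem:velocity}
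Let $(\ph_t,\alpha_t)$ be a curve in $\Vir$ with velocity $(u_t,a_t)$, and set $f_t=\log\ph_t'$. Then
\begin{equation}\label{eq:velocity}
\dot f_t=u_t'\circ\ph_t\qquad\text{and}\qquad\dot\alpha_t=a_t+\frac12\beta(\dot f_t,f_t).
\end{equation}
\end{lemma}
\begin{proof}
The first formula follows by differentiating $\dot\ph_t=u_t\circ\ph_t$ in $x$. Next, we write $(\ph_{t+\tau},\alpha_{t+\tau})=(\chi_\tau,b_\tau)(\ph_t,\alpha_t)$. The derivatives of $\log\chi_\tau'$ and $b_\tau$ at $\tau=0$ are $u_t'$ and $a_t$. Hence \eqref{eq:product} gives $\dot\alpha_t=a_t+\frac12\beta(u_t'\circ\ph_t,f_t)$.
\end{proof}

We call a curve {\em horizontal} if $a_t=0$ at all times. By \eqref{eq:velocity}, this means that $(f_t,\alpha_t)$ is horizontal in the H-type group $\V\oplus\R$, for the right invariant distribution. Every curve in $G$ has a horizontal lift with any prescribed initial value of $\alpha$. Along this lift, $\alpha$ increases by the {\em area}
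\begin{equation}\label{eq:area}
\cA=\frac12\int\beta(\dot f_t,f_t)\,dt.
\end{equation}

\section{Weak metrics on the Virasoro--Bott group}\label{sect:metrics}

Let $\lambda=(\lambda_k)_{k\in\Z}$ be an even sequence of positive numbers with at most polynomial growth. We set
\[
\|u\|_\lambda^2=\sum_{k\in\Z}\lambda_k|\hat u_k|^2,\qquad\|(u,a)\|_\lambda^2=\|u\|_\lambda^2+a^2.
\]
The first formula describes all continuous, rotation invariant scalar products on vector fields. The second one defines a {\em graded} right invariant metric on $\Vir$. The $H^s$ metric corresponds to $\lambda_k=(1+k^2)^s$.

The length of a curve is the integral of the norm of its velocity. Taking the infimum of the lengths, we get the geodesic distances $d_\lambda$ on $\Vir$ and $d_\lambda^G$ on $G$. They are symmetric and right invariant, and they satisfy the triangle inequality. The projection onto $G$ does not increase lengths, so
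\begin{equation}\label{eq:projection}
d_\lambda((\ph,\alpha),(\psi,\gamma))\ge d^G_\lambda(\ph,\psi).
\end{equation}

\begin{remark}\label{rem:positive}\em
Suppose that $\sum_k\lambda_k^{-1}<\infty$, as for the $H^s$ metric with $s>1/2$. Then $\|u\|_\infty\le C\|u\|_\lambda$ by the Cauchy--Schwarz inequality. Integrating $\dot\ph_t=u_t\circ\ph_t$, we obtain
\[
\max_{x\in S^1}\dist(\ph(x),\psi(x))\le C\,d_\lambda^G(\ph,\psi).
\]
Hence $d^G_\lambda$ separates points.
\end{remark}

For the $H^{3/2}$ metric on $G$ we use the notation $\|u\|_*$ and $d_*$. Since $\nv{u'}^2=\sum_k|k|^3|\hat u_k|^2$ and $\|u-\hat u_0\|_\infty\le C\nv{u'}$, for every $x_0\in S^1$ we have
\begin{equation}\label{eq:star}
\nv{u'}\le\|u\|_*\le C\big(\nv{u'}+|u(x_0)|\big).
\end{equation}

\section{Degenerate geodesic distances}

The following theorem is the analogue in $\Vir$ of the vanishing of central distances proved in \cite{MT}.

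\begin{theorem}[Collapse of the center]\label{thm:collapse}
If $\liminf_{k\to\infty}\lambda_k/k^3=0$, then for all $\ph,\psi\in G$ and $\alpha,\gamma\in\R$ we have
\[
d_\lambda((\ph,\alpha),(\psi,\gamma))=d^G_\lambda(\ph,\psi).
\]
\end{theorem}
\begin{proof}
We fix $b>0$ and an integer $k\ge1$. We choose $r>0$ with $\cosh r=1+b/k$ and we consider the positive function
\[
m(y)=\cosh r+\sinh r\,\cos ky.
\]
Two elementary integrations give
\begin{equation}\label{eq:integrals}
\frac1{2\pi}\int_0^{2\pi}\frac{dy}{m}=1,\qquad\frac1{2\pi}\int_0^{2\pi}\frac{(m')^2}{m}\,dy=k^2(\cosh r-1)=kb.
\end{equation}
We define $\chi$ by $\chi^{-1}(y)=\int_0^y1/m$. The function $1/m$ has period $2\pi/k$ and mean one. Thus $\chi$ commutes with the translation by $2\pi/k$ and defines an element of $G$. It satisfies $\chi'=m\circ\chi$, hence $F=\log\chi'$ has derivative $F'=m'\circ\chi$.

Consider the closed curve
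\[
\ph_t(x)=\chi(x-t)+t,\qquad 0\le t\le 2\pi/k,
\]
which starts and ends at $\chi$. Here $f_t(x)=F(x-t)$. The substitution $y=\chi(x)$ and \eqref{eq:integrals} yield
\[
\beta(\dot f_t,f_t)=-\frac1{2\pi}\int_0^{2\pi}(F')^2\,dx=-kb.
\]
The area \eqref{eq:area} is therefore $-\pi b$, independently of $k$, and a horizontal lift joins $(\chi,0)$ to $(\chi,-\pi b)=(\id,-\pi b)(\chi,0)$.

The velocity of $\ph_t$ contains only the frequencies $0$ and $\pm k$:
\[
u_t(y)=1-m(y-t)=-\frac bk-\sinh r\,\cos k(y-t).
\]
Since $\sinh^2r=\frac bk\big(2+\frac bk\big)$, right invariance gives
\[
d_\lambda\big(e,(\id,-\pi b)\big)^2\le\frac{4\pi^2}{k^2}\Big(\lambda_0\frac{b^2}{k^2}+\frac{\lambda_k}{2}\sinh^2r\Big)
=4\pi^2\Big(\frac{\lambda_0b^2}{k^4}+\frac{\lambda_k}{k^3}\,b\Big(1+\frac b{2k}\Big)\Big).
\]
The right hand side tends to zero along a sequence of integers $k$. As $b>0$ is arbitrary and $d_\lambda(e,g)=d_\lambda(e,g^{-1})$, we have $d_\lambda(e,(\id,\alpha))=0$ for every $\alpha\in\R$. By right invariance, any two points with the same projection on $G$ are at distance zero.

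Finally, a curve from $\ph$ to $\psi$ has a horizontal lift of the same length that starts at $(\ph,\alpha)$. Its endpoint is at distance zero from $(\psi,\gamma)$. This proves the inequality opposite to \eqref{eq:projection}.
\end{proof}

\begin{remark}\em
The functions $w_k=k^{-1/2}\cos kx$ have a fixed norm in $\V$. To leading order as $k\to\infty$, the curve used in the proof is
\[
f_t\sim\sqrt{2b}\,\big(\cos(kt)\,w_k+\sin(kt)\,Jw_k\big).
\]
It thus runs close to the plane spanned by $w_k$ and $Jw_k$. The higher order terms keep $\ph_t$ inside the $k$-fold cover of the M\"obius group.
\end{remark}

\begin{corollary}\label{cor:minimizing}
If $\liminf_{k\to\infty}\lambda_k/k^3=0$, then every length minimizing curve in $\Vir$ is horizontal.
\end{corollary}
\begin{proof}
A curve that is not horizontal is strictly longer than its projection. By Theorem~\ref{thm:collapse}, the length of the projection is at least the $d_\lambda$ distance between the endpoints of the curve.
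\end{proof}

The central velocity $a_t$ is constant along geodesics, and it is proportional to the dispersion coefficient of the geodesic equation, \cite{KW,Mis}. Hence for $s<3/2$ no arc of a geodesic with nonzero dispersion is minimizing.

\section{Nondegenerate geodesic distances}

The $H^{3/2}$ norm does not control the Lipschitz constant of a vector field. What it controls is the action of the flow on $\V$. For $\ph\in G$, we define
\[
K(\ph)=\sup\big\{\nv{f\circ\ph}:\ f\text{ smooth},\ \nv f\le1\big\}.
\]
This quantity is submultiplicative and equals one on rotations. By \eqref{eq:Douglas} and a change of variables,
\begin{equation}\label{eq:Lip}
K(\ph)\le 2\exp\big(2\|\log\ph'\|_\infty\big).
\end{equation}
Moreover $K(\ph^{-1})=K(\ph)$, because \eqref{eq:Htype} and \eqref{eq:invariance} give
\[
\nv{f\circ\ph^{-1}}=\sup_{\nv g\le1}\beta(f,g\circ\ph)\le K(\ph)\nv f,
\]
where the supremum is over smooth functions.

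\subsection{An estimate for the area}

\begin{lemma}\label{lem:Gronwall}
Let $\ph_t$ be a curve in $G$ with $\ph_0=\id$, and set $y(t)=\int_0^t\nv{u_\tau'}\,d\tau$. Then $K(\ph_t)\le e^{y(t)}$. In particular, $K(\ph)\le e^{d_*(\id,\ph)}$ for all $\ph\in G$.
\end{lemma}
\begin{proof}
For a smooth function $g_0$, we set $g=g_0\circ\ph_t^{-1}$, so that $\dot g=-ug'$. Passing to Fourier coefficients and symmetrizing, we find
\[
\frac d{dt}\nv g^2=-2\ban{g,ug'}_\V=-i\sum_{j,l\in\Z}\big(|j|\,l+|l|\,j\big)\,\hat u_{-j-l}\,\hat g_j\,\hat g_l.
\]
The terms where $j$ and $l$ have opposite signs vanish. Using the Cauchy--Schwarz inequality and the identity $\sum_{j=1}^{n-1}j(n-j)=(n^3-n)/6$, we get
\[
\Big|\frac d{dt}\nv g^2\Big|\le4\Big(\sum_{j,l\ge1}jl\,|\hat u_{j+l}|^2\Big)^{1/2}\sum_{j\ge1}j|\hat g_j|^2\le\frac1{\sqrt3}\,\nv{u'}\nv g^2.
\]
Gronwall's lemma yields $K(\ph_t^{-1})\le e^{y(t)}$. The last claim follows from \eqref{eq:star}.
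\end{proof}

\begin{theorem}[Separation of points]\label{thm:separation}
If $\liminf_{k\to\infty}\lambda_k/k^3>0$, then $d_\lambda$ separates points, and $d_\lambda(e,(\id,\alpha))=|\alpha|$ for small $|\alpha|$.
\end{theorem}
\begin{proof}
By assumption, $\|u\|_*\le C_0\|u\|_\lambda$ for some $C_0>0$. In view of \eqref{eq:projection}, Remark~\ref{rem:positive} and right invariance, we only have to estimate $d_\lambda(e,(\id,\alpha))$.

Consider a curve $(\ph_t,\alpha_t)$, $0\le t\le1$, from $e$ to $(\id,\alpha)$, of length $L\le1$. Let $\ell\le L$ be the length of its projection. By \eqref{eq:velocity} and Lemma~\ref{lem:Gronwall}, we have $\nv{\dot f_t}\le e^{y(t)}\dot y(t)$. Since $f_0=0$, it follows that $\nv{f_t}\le e^{y(t)}-1$. As $y(1)\le C_0\ell$, the inequality in \eqref{eq:Htype} gives
\[
|\cA|\le\frac12\int_0^1(e^{y}-1)e^{y}\dot y\,dt=\frac14\big(e^{y(1)}-1\big)^2\le C_1\ell^2,
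\]
where $C_1$ only depends on $C_0$. From \eqref{eq:velocity} we deduce
\[
|\alpha|\le C_1\ell^2+\int_0^1|a_t|\,dt\le(C_1+1)L.
\]
Thus $d_\lambda(e,(\id,\alpha))\ge\min\{1,|\alpha|/(C_1+1)\}$, proving the first claim. Minkowski's inequality also gives
\[
L^2\ge\ell^2+\Big(\int_0^1|a_t|\,dt\Big)^2\ge\ell^2+\alpha^2-2C_1|\alpha|\ell^2.
\]
If $|\alpha|\le\min\{1,1/(2C_1)\}$, every curve from $e$ to $(\id,\alpha)$ therefore has length at least $|\alpha|$. This value is attained by $t\mapsto(\id,t\alpha)$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{intro:Sobolev}]
For $s\ge3/2$ we apply Theorem~\ref{thm:separation}. For $s<3/2$, Theorem~\ref{thm:collapse} identifies $d_s$ with the $H^s$ distance of the projections on $G$. The latter separates points for $s>1/2$, by Remark~\ref{rem:positive}. It vanishes identically for $s=1/2$ by \cite{BBHM13}, hence also for all smaller orders.
\end{proof}

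\subsection{The Weil--Petersson completion}

The Lebedev--Milin inequality, see for instance \cite{OPS}, states that every real $f\in H^{1/2}$ satisfies
\begin{equation}\label{eq:LM}
\frac1{2\pi}\int_0^{2\pi}e^f\,dx\le\exp\Big(\hat f_0+\frac12\nv f^2\Big).
\end{equation}
We represent the elements of $\V$ by functions with zero mean. Then $f\mapsto e^f$ is continuous from $\V$ to $L^1$, by \eqref{eq:LM} and the bound $|e^f-e^g|\le|f-g|(e^f+e^g)$. The formula
\begin{equation}\label{eq:chart}
\ph(x)=\theta+2\pi\,\frac{\int_0^xe^f}{\int_0^{2\pi}e^f}
\end{equation}
defines a bijection $(\theta,f)\mapsto\ph$ from $S^1\times\V$ onto $\WP$. We equip $\WP$ with the complete metric
\[
\delta(\ph,\psi)=\dist(\ph(0),\psi(0))+\nv{\log\ph'-\log\psi'}.
\]
The group $G$ is dense in $\WP$, and convergence for $\delta$ implies uniform convergence.

\begin{lemma}\label{lem:compact}
For every compact set $\mathcal C\subset\V$, the function $K$ is bounded on the set $\{\ph\in G:\log\ph'\in\mathcal C\}$.
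\end{lemma}
\begin{proof}
Suppose first that $f=\log\ph'$ satisfies $\nv f\le1/2$. After a rotation, $\ph(0)=0$. Let $\ph_t$ correspond to $(0,tf)$ in \eqref{eq:chart}. By \eqref{eq:velocity} and Lemma~\ref{lem:Gronwall},
\[
\dot y=\nv{u_t'}=\nv{f\circ\ph_t^{-1}}\le e^y/2.
\]
It follows that $1-e^{-y(1)}\le1/2$, so $K(\ph)\le2$.

Now we cover $\mathcal C$ by finitely many balls of radius $1/2$ with smooth centers $f_j$. Suppose that $f=\log\ph'$ lies in the $j$-th ball. Let $\chi\in G$ correspond to $(0,f-f_j)$ and set $\psi=\ph\circ\chi^{-1}$. Then $(\log\psi')\circ\chi$ differs from $f_j$ by a constant. Since $\log\psi'$ vanishes somewhere, $\|\log\psi'\|_\infty\le\osc f_j$. The first step and \eqref{eq:Lip} give $K(\ph)\le K(\psi)K(\chi)\le4e^{2\osc f_j}$.
\end{proof}

\begin{proposition}\label{prop:Cauchy}
A sequence $\ph_n$ in $G$ is Cauchy for $d_*$ if and only if it is Cauchy for $\delta$. In this case, the same is true of $\ph_n^{-1}$.
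\end{proposition}
\begin{proof}
Let $\ph_n$ correspond to $(\theta_n,f_n)$. Suppose that it is Cauchy for $d_*$, so that $d_*(\id,\ph_n)\le R$ for some $R$. Along a curve of length $\ell\le1$ from $\ph_n$ to $\ph_m$ we have $K\le e^{R+1}$. Then \eqref{eq:velocity} gives $\nv{f_n-f_m}\le e^{R+1}\ell$, and Remark~\ref{rem:positive} gives $\dist(\theta_n,\theta_m)\le C\ell$. Hence $\ph_n$ is Cauchy for $\delta$.

Conversely, suppose that $\ph_n$ is Cauchy for $\delta$. The closed convex hull of the $f_n$ is compact, and Lemma~\ref{lem:compact} provides a bound $K_0$ for $K$ on the corresponding set. We join $\ph_n$ to $\ph_m$ by the curve $\psi_t$ with coordinates $(\vartheta_t,(1-t)f_n+tf_m)$, where $\vartheta_t$ runs along a shortest arc at constant speed. Its velocity satisfies
\[
\nv{u_t'}=\nv{(f_m-f_n)\circ\psi_t^{-1}}\le K_0\nv{f_m-f_n},\qquad|u_t(\vartheta_t)|=\dist(\theta_n,\theta_m).
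\]
By \eqref{eq:star}, we get $d_*(\ph_n,\ph_m)\le C(K_0+1)\delta(\ph_n,\ph_m)$.

It remains to study the inverses. They converge uniformly, since $\ph_n$ converges uniformly to a homeomorphism. In $\V$ we have $\log(\ph_n^{-1})'=-f_n\circ\ph_n^{-1}$. Given $\varepsilon>0$, we choose a smooth $g$ with $\nv{f_n-g}\le\varepsilon$ for large $n$. For these $n$,
\[
\nv{f_n\circ\ph_n^{-1}-g\circ\ph_n^{-1}}\le K_0\varepsilon.
\]
The functions $g\circ\ph_n^{-1}$ converge uniformly. They are bounded in $H^1$, because \eqref{eq:LM} and \eqref{eq:chart} yield
\[
\int_0^{2\pi}\big|(g\circ\ph_n^{-1})'\big|^2=\int_0^{2\pi}\frac{(g')^2}{\ph_n'}\le2\pi\|g'\|_\infty^2\exp\big(\nv{f_n}^2\big).
\]
By interpolation they converge in $\V$. As $\varepsilon$ is arbitrary, $\ph_n^{-1}$ is Cauchy for $\delta$.
\end{proof}

Applying the proposition to the sequence $\ph_1,\id,\ph_2,\id,\dots$, we see that $d_*(\id,\ph_n)\to0$ if and only if $\delta(\id,\ph_n)\to0$.

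\section{Closure of the positive energy representations}\label{sect:rep}

\subsection{Lowest weight representations}

Let $\tVir$ be the universal cover of $\Vir$. Given a unitary representation $U$ of $\tVir$, a vector is {\em smooth} if its orbit map is smooth. The smooth vectors are preserved by $U$ and by the derived representation $dU$. On them, we define operators $L_n$ and $Z$ by requiring
\begin{equation}\label{eq:dU}
dU(u,a)=i\sum_{n\in\Z}\hat u_nL_n+i(\kappa_1a+\kappa_2\hat u_0)Z.
\end{equation}
The universal real constants $\kappa_1\ne0$ and $\kappa_2$ are fixed by the Virasoro relations
\[
[L_m,L_n]=(m-n)L_{m+n}+\frac{m^3-m}{12}\,\delta_{m+n,0}\,Z.
\]
The operator $L_{-n}$ is the formal adjoint of $L_n$. A smooth unit vector $v$ has {\em lowest weight} $(c,h)$ if $Zv=cv$, $L_0v=hv$ and $L_nv=0$ for all $n>0$. We call $(c,h)$ {\em unitary} if the Virasoro algebra has a unitary module with this lowest weight.

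We use the following standard facts.
\begin{enumerate}
\item[(I)] Every pair with $c\ge1$ and $h\ge0$ is unitary, and every unitary pair has $c,h\ge0$, \cite{KR}.
\item[(II)] For a unitary pair, the irreducible module integrates to a unitary representation $U_{c,h}$ of $\tVir$ on its Hilbert completion $\cH$. The Fr\'echet space $\cH^\infty=\bigcap_j\mathrm{dom}(L_0^j)$ is invariant, and the action on it is smooth, \cite{GW,TL,NS}. Central elements act by scalars, so $U_{c,h}$ induces a homomorphism $\pi_{c,h}:G\to\PU(\cH)$.
\item[(III)] The Fock space $\cF$ over $\V$ has a vacuum $\Omega$, unitary Weyl operators $W(f)$, and a unitary representation $U_\cF$ of $\tVir$ where central elements act by scalars. We have $L_0\ge0$, and $\Omega$ has lowest weight $(1,0)$. For a fixed sign $\epsilon=\pm1$, for $f_1,f_2,f\in\V$ and for $g\in\tVir$ over $\ph\in G$,
\begin{gather*}
W(f_1)W(f_2)=e^{\frac{i\epsilon}2\beta(f_1,f_2)}W(f_1+f_2),\qquad\ban{\Omega,W(f)\Omega}=e^{-\nv f^2/4},\\
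U_\cF(g)W(f)U_\cF(g)^{-1}=W(f\circ\ph^{-1}).
\end{gather*}
Both $U_\cF$ and the Weyl operators of smooth functions act smoothly on $\cF^\infty=\bigcap_j\mathrm{dom}(L_0^j)$, \cite{Seg,GW,TL}.
\end{enumerate}

For the lowest weight vector $v$ of $U_{c,h}$ and any $g\in\tVir$ over $\ph\in G$, we set
\[
A_{c,h}(\ph)=|\ban{v,U_{c,h}(g)v}|\le1.
\]
The next lemma is the usual uniqueness of lowest weight representations.

\begin{lemma}\label{lem:unique}
Let $U'$ be a unitary representation of $\tVir$ with a vector $v'$ of lowest weight $(c,h)$. Then $(c,h)$ is unitary and $|\ban{v',U'(g)v'}|=A_{c,h}(\ph)$ for every $g$ over $\ph$. In particular, for unitary pairs we have
\begin{equation}\label{eq:multiplicative}
A_{c+c',h+h'}=A_{c,h}\,A_{c',h'}.
\end{equation}
\end{lemma}
\begin{proof}
The Virasoro relations determine the scalar products of the vectors $L_{-n_1}\cdots L_{-n_j}v'$. Hence $(c,h)$ is unitary, and there is an isometry $S$ from $\cH$ to the space of $U'$, with $Sv=v'$, that intertwines $L_n$ and $Z$ on finite sums of eigenvectors of $L_0$. We write $U=U_{c,h}$. For every smooth vector $\eta$ of $U'$, we obtain
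\[
\ban{S\,dU(X)\xi,\eta}+\ban{S\xi,dU'(X)\eta}=0
\]
when $\xi$ is such a finite sum and $X=(u,a)$, with $u$ a trigonometric polynomial. By continuity, this holds for all $\xi\in\cH^\infty$ and all $X$. Thus $\ban{SU(g_t)v,U'(g_t)\eta}$ is constant along any curve $g_t$. Taking a curve from the unit element to $g$ and $\eta=U'(g)^{-1}v'$, we get $\ban{U(g)v,v}=\ban{U'(g)v',v'}$. Formula \eqref{eq:multiplicative} follows by considering a tensor product.
\end{proof}

\subsection{The induced topology}

From now on we fix a unitary pair $(c,h)$ with $c>0$, and we write $U=U_{c,h}$ and $\pi=\pi_{c,h}$.

\begin{proposition}\label{prop:topology}
For a sequence $\ph_n$ in $G$, we have $\pi(\ph_n)\to1$ if and only if $d_*(\id,\ph_n)\to0$.
\end{proposition}
\begin{proof}
Let $\xi$ be a unit vector with $L_0\xi=(h+N)\xi$. The vectors $L_j\xi$ are mutually orthogonal. For $j>N$ we have $L_j\xi=0$, hence
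\begin{equation}\label{eq:norms}
\|L_{-j}\xi\|^2=2j(h+N)+\frac c{12}(j^3-j).
\end{equation}
Then \eqref{eq:dU} gives $\|dU(u,0)\xi\|\le C_\xi\|u\|_*$. Consider a curve of $H^{3/2}$ length $\ell$ from $\id$ to $\ph$, and its horizontal lift $g_t$ to $\tVir$, $0\le t\le1$, starting at the unit element. We have
\[
\frac d{dt}U(g_t)^{-1}\xi=-U(g_t)^{-1}dU(u_t,0)\xi,\qquad\text{so}\qquad\|U(g_1)\xi-\xi\|\le C_\xi\,\ell.
\]
The eigenvectors of $L_0$ span a dense subspace. Therefore $d_*(\id,\ph_n)\to0$ implies $\pi(\ph_n)\to1$.

Conversely, suppose that $\pi(\ph_n)\to1$, and choose $g_n\in\tVir$ over $\ph_n$. We divide the argument into three steps.

{\em Step 1: $A_{c',h'}(\ph_n)\to1$ for every unitary pair $(c',h')$.} We first find one pair $(c_0,h_0)$ with this property and with $c_0,h_0>0$. If $h>0$, we take $(c,h)$. If $h=0$, then $L_{-1}v=0$ and $L_2L_{-2}v=\frac c2v$. It follows that
\[
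L_{-2}v\otimes v-v\otimes L_{-2}v
\]
is a nonzero multiple of a vector of lowest weight $(2c,2)$ for $U\otimes U$. Up to phases, $(U\otimes U)(g_n)$ tends strongly to the identity. By Lemma~\ref{lem:unique}, we may take $(c_0,h_0)=(2c,2)$.

For a large integer $m$, the pair $(mc_0-c',mh_0-h')$ is unitary by (I). Then \eqref{eq:multiplicative} gives
\[
A_{c_0,h_0}^m=A_{c',h'}\,A_{mc_0-c',\,mh_0-h'}\le A_{c',h'},
\]
and the claim follows.

{\em Step 2: $\nv{\log\ph_n'}\to0$.} We set $E(\ph)=\log(\ph^{-1})'=-(\log\ph')\circ\ph^{-1}$. The chain rule and \eqref{eq:invariance} give
\[
E(\ph\circ\psi)=E(\ph)+E(\psi)\circ\ph^{-1},\qquad
\beta\big(E(\ph),E(\psi)\circ\ph^{-1}\big)=\beta\big((\log\ph')\circ\psi,\log\psi'\big).
\]
For $g\in\tVir$ over $(\ph,\alpha)\in\Vir$, we define
\[
U'(g)=e^{i\epsilon\alpha}\,W(E(\ph))\,U_\cF(g).
\]
By (III) and \eqref{eq:product}, this is a unitary representation for which $\Omega$ is smooth and central elements act by scalars. Since $E$ vanishes on rotations, the operators $L_0$ of $U'$ and of $U_\cF$ differ by a constant. Thus $\Omega$ is an eigenvector of $L_0$ at the bottom of its spectrum. As $L_j$ lowers the eigenvalue by $j$, the vector $\Omega$ has some lowest weight $(c',h')$ for $U'$.

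We apply Lemma~\ref{lem:unique} and Step 1 to both $U_\cF$ and $U'$, obtaining
\[
|\ban{\Omega,U_\cF(g_n)\Omega}|\to1\qquad\text{and}\qquad|\ban{\Omega,W(E(\ph_n))U_\cF(g_n)\Omega}|\to1.
\]
The first limit provides phases $z_n$ with $\|U_\cF(g_n)\Omega-z_n\Omega\|\to0$. The second one then yields
\[
e^{-\nv{E(\ph_n)}^2/4}=\ban{\Omega,W(E(\ph_n))\Omega}\to1.
\]
Since also $\pi(\ph_n^{-1})\to1$, the same conclusion holds for $E(\ph_n^{-1})=\log\ph_n'$.

{\em Step 3: $\ph_n(0)\to0$.} We write $\ph_n=R_{\theta_n}\circ\chi_n$, where $R_\theta$ is the rotation by $\theta$ and $\chi_n(0)=0$. By Step 2, $\delta(\id,\chi_n)\to0$. Proposition~\ref{prop:Cauchy} and the first part of the proof give $\pi(\chi_n)\to1$, hence $\pi(R_{\theta_n})\to1$. Now $\pi(R_\theta)$ is the class of $e^{i\theta L_0}$. By \eqref{eq:norms} applied to $v$, both $h+2$ and $h+3$ are eigenvalues of $L_0$. This forces $e^{i\theta_n}\to1$.

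We have shown that $\delta(\id,\ph_n)\to0$, and Proposition~\ref{prop:Cauchy} completes the proof.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{intro:closure}]
The group $\PU(\cH)$ is Polish, so it is complete for its two-sided uniformity, \cite[Section~1.2]{BK}. In other words, a sequence $p_n$ converges if and only if both $p_np_m^{-1}$ and $p_n^{-1}p_m$ tend to $1$ as $n,m\to\infty$.

Suppose that $\ph_n\in G$ converges in $\WP$. By Proposition~\ref{prop:Cauchy} and the right invariance of $d_*$, both $\ph_n\circ\ph_m^{-1}$ and $\ph_n^{-1}\circ\ph_m$ tend to $\id$ for $d_*$. Proposition~\ref{prop:topology} shows that $\pi(\ph_n)$ converges. Conversely, if $\pi(\ph_n)$ converges, the same proposition gives
\[
d_*(\ph_n,\ph_m)=d_*(\ph_n\circ\ph_m^{-1},\id)\to0,
\]
and $\ph_n$ converges in $\WP$ by Proposition~\ref{prop:Cauchy}.

Interlacing two convergent sequences, we see that they have the same limit in $\WP$ exactly when their images have the same limit. Hence $\pi$ extends to a bijection $\bar\pi:\WP\to\overline{\pi(G)}$ such that, for $\ph_n\in G$,
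\[
\ph_n\to\ph\quad\text{if and only if}\quad\pi(\ph_n)\to\bar\pi(\ph).
\]
Both spaces are metrizable, and $G$ and $\pi(G)$ are dense in them. A diagonal argument shows that $\bar\pi$ is a homeomorphism.

Finally, let $\ph_n\to\ph$ and $\psi_n\to\psi$, with $\ph_n,\psi_n\in G$. Then $\pi(\ph_n\circ\psi_n)\to\bar\pi(\ph)\bar\pi(\psi)$. Thus $\ph_n\circ\psi_n$ converges in $\WP$, necessarily to its uniform limit $\ph\circ\psi$. This proves that $\bar\pi(\ph\circ\psi)=\bar\pi(\ph)\bar\pi(\psi)$.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{intro:scales}]
For $s>3/2$, the map $\ph\mapsto\log\ph'$ is continuous from $\mathcal D^s$ to $H^{s-1}\subset H^{1/2}$. For $1/2<\mu\le1$, it is continuous from the $C^{1,\mu}$ diffeomorphisms to $C^{0,\mu}$, which embeds in $H^{1/2}$ by \eqref{eq:Douglas}. Both groups therefore embed continuously in $\WP$, and we may restrict $\bar\pi$ to them.

For the negative statements, by Theorem~\ref{intro:closure} it suffices to find $\ph_n\in G$ tending to $\id$ in the given norm, with $\nv{\log\ph_n'}$ bounded away from zero. The lacunary sums
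\[
f_n=n^{-1/2}\sum_{j=1}^n2^{-j/2}\cos(2^jx)
\]
have $C^{0,1/2}$ norm $O(n^{-1/2})$, while $\nv{f_n}^2=1/2$. The diffeomorphisms with coordinates $(0,f_n)$ settle the $C^{1,1/2}$ case.

For the $H^{3/2}$ norm, we take smooth functions $\zeta_n:S^1\to[0,1]$ that tend to zero in $H^{1/2}$, each equal to one on some interval and to zero on another, see \cite[Lemma~1]{BHP}. Let $\ph_n(0)=0$ and let $\ph_n'$ be proportional to $1-(1-\varepsilon_n)\zeta_n$, with $0<\varepsilon_n<1$. For any choice of $\varepsilon_n$, we have $\ph_n\to\id$ in $H^{3/2}$. The values of $\log\ph_n'$ on the two intervals differ by $|\log\varepsilon_n|$. By \eqref{eq:Douglas}, we get $\nv{\log\ph_n'}\ge1$ when $\varepsilon_n$ is small enough.
\end{proof}

\end{document}
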